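\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\wnorm}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\scalar}[1]{\langle #1\rangle}

\begin{document}

\title{Regularization by noise for elliptic equations\\ via nonlinear stochastic reconstruction}
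\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kern (2021) proved a stochastic reconstruction theorem and proposed it as a tool for regularization by noise with several parameters. We develop a nonlinear form of its mechanism for a problem with no time direction, the equation $(1-\Delta)u=b(u)+\xi$ on the torus. Let $\xi$ be three-dimensional white noise and let $b$ be a distribution of Hölder regularity $\alpha>-2$. We show that the set of \emph{all} solutions of the equation with mollified drift converges, without renormalization, to a finite set of odd cardinality. For small $b$ this set is a single point with high probability. The exponent $-2$ is optimal. The result is a special case of a theorem for Gaussian noises in any dimension, which assumes only a lower bound on the covariance.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Elliptic regularization by noise in a nutshell}

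A differential equation with an irregular drift can become well-posed when a rough noise is added. For example, $dX=b(X)dt+dW^H$ has a unique solution if $W^H$ is a fractional Brownian motion and $b\in C^\alpha$ with $\alpha>1-\frac1{2H}$, even when $b$ is only a distribution \cite{CG}. The main tool of the subject is Lê's stochastic sewing lemma \cite{Le}. It relies on the solution being adapted to a filtration in time.

Kern \cite{Kern} carried Lê's idea over to Hairer's reconstruction theorem \cite{Hairer,CZ}: in $d$ dimensions, random cancellations are worth $d/2$ derivatives. He suggested that this should lead to regularization by random fields, including fields that are specified by a spectral density and have no convenient filtration. He also pointed out that it was unclear whether reconstruction would offer anything here that sewing does not. The work on several parameters in \cite{BHR,BHK,BK} concerns hyperbolic equations, whose solutions still have a past.

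In this paper we consider an equation whose solutions have no past:
\begin{equation}\label{eq:intro}
(1-\Delta)u=b(u)+\xi\qquad\text{on }\T=(\R/\mathbb Z)^d .
\end{equation}
Each value $u(x)$ depends on the noise everywhere. Uniqueness is classical if $b$ is non-increasing or has a small Lipschitz constant \cite{BP,GM}. It fails for general smooth $b$, which is a central difficulty in the Parisi--Sourlas approach to stochastic quantization \cite{PS,ADG}. What survives for smooth $b$ is that, for a generic right-hand side, there are finitely many solutions and they persist under perturbation \cite{Smale,FT}. This is the appropriate notion of well-posedness for \eqref{eq:intro}. Its proof needs $b\in C^1$, and we ask how much of this regularity the noise can replace. For white noise our answer is the following.

\begin{theorem}\label{thm:intro}
Let $\xi$ be white noise on $\mathbb T^3$ and $b\in C^\alpha(\R)$ with $\alpha>-2$. As a mollification of $b$ is removed, the set of all solutions of \eqref{eq:intro} converges in probability to a finite set of odd cardinality, and the number of solutions converges to this cardinality. The limit does not depend on the mollification. It is a single point with probability tending to one as $\norm b_{C^\alpha}\to0$. If $b$ is a bounded Borel function, it is the set of all weak solutions of \eqref{eq:intro}.

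For every $\alpha<-2$ there are smooth drifts tending to $0$ in $C^\alpha$ whose equations have solutions tending to infinity.
\end{theorem}

The natural comparison is the stochastic heat equation in one space dimension. It has the same scaling: its parabolic dimension is $3$ and its solution has regularity almost $\frac12$. For that equation, Gyöngy and Pardoux treated measurable drifts \cite{GP}. Strong uniqueness for $\alpha>-1$ is proved in \cite{ABLM} and weak uniqueness for $\alpha>-\frac32$ in \cite{BM24}, in both cases among adapted solutions. Non-adapted solutions are covered for bounded drifts in \cite{BM19}. Theorem \ref{thm:intro} reaches below all these exponents, although adaptedness is not available. We know of no earlier result of this kind for elliptic equations, even for Hölder continuous $b$.

More generally, suppose that $Z=(1-\Delta)^{-1}\xi$ is a Gaussian field with at least the local randomness of a fractional field of index $H$. Our condition then reads
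\begin{equation}\label{eq:alphastar}
\alpha>\alpha_*:=\max\Big\{1-\frac d{2H},\,-\frac1H\Big\}.
\end{equation}
Both exponents have a heuristic explanation. At scale $r$, the potential $b'(Z)$ of the linearized equation has size $r^{H(\alpha-1)}$. The first condition says that this exponent exceeds $-d/2$, which is exactly the gain of stochastic reconstruction. Next, a component of $b$ at frequency $N$ lowers the energy of the problem by about $N^{-2\alpha-2/H}$ in second order perturbation theory. The second condition says that these corrections are summable.

Let us describe the proof. For a fixed smooth function $w$, the germ $b(Z+w)$ has square root cancellations. We need them for $w=u-Z$, which is rough and depends on all of the noise. We therefore solve the equation one range of scales at a time, starting with the finest. At each scale this produces an effective force, which is a function of the coarse part of $u$. Two observations make the induction close.

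\begin{itemize}
\item The derivative of the effective force is barely Hölder continuous, so the anticipating part of $u$ cannot be removed by a Taylor expansion. However, within one coarse cell this part is a small Lipschitz perturbation of finitely many Gaussian variables. It changes probabilities by at most a factor $2$, so the full gain of $d/2$ survives.
\item The means of the nonlinear corrections to the force cannot be summed in absolute value. Those of the corrections to the \emph{energy} can, and Gaussian integration by parts turns a bound on the energy into the bound that we need.
\end{itemize}

\begin{remark}
We do not apply the theorem of \cite{Kern} directly, but we follow its scheme: expand in wavelets, estimate a mean, and use square root cancellation for the rest. Several other ingredients have known origins. Effective forces come from the renormalization group approach to singular SPDEs \cite{Kup,Duch}. Each step is a variational Lyapunov--Schmidt reduction \cite{AZ}. The splitting of the Green function is that of \cite{BCR}, and the rapidly decreasing scales are in the tradition of \cite{FS}. The change of variables is a local, finite-dimensional case of Ramer's \cite{Ramer}, and it plays the role that Girsanov's theorem has in \cite{Davie}.
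\end{remark}

\subsection{The structure of this paper}

Section \ref{sec:prelim} introduces the drifts and the noises. Section \ref{sec:main} states the results, and Section \ref{sec:proof} proves the main one. In Section \ref{sec:opt} we show that $-1/H$ cannot be improved, and in Section \ref{sec:WN} we treat white noise. The appendix collects the facts about wavelets, concentration and regular values that are used in the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Distributions and Hölder continuity}

We write $\norm\cdot$ for supremum norms and the associated operator norms, $\scalar{\cdot,\cdot}$ for the scalar product of $L^2(\T)$, and $|x-y|$ for the distance on $\T$.

Let $b=\sum_Nb^{(N)}$, $N\in\{1,2,4,\dots\}$, be the Littlewood--Paley decomposition of a tempered distribution on $\R$. For $N\ge2$, the Fourier transform of $b^{(N)}$ is supported in $\{N/2\le|\tau|\le2N\}$. The space $C^\alpha=B^\alpha_{\infty,\infty}(\R)$ has the norm
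\[
\norm b_{C^\alpha}=\sup_N N^\alpha\norm{b^{(N)}} .
\]
Bounded Borel functions belong to $C^\alpha$ for $\alpha\le 0$, and finite measures belong to $C^{-1}$.

We write $b_n\rightharpoonup b$ in $C^\alpha$ if $(b_n)$ is bounded in $C^\alpha$ and converges to $b$ as a tempered distribution. In that case $b_n^{(N)}\to b^{(N)}$ locally uniformly for every $N$. A drift is called \emph{smooth} if it and all its derivatives are bounded. The usual mollifications of $b\in C^\alpha$ are smooth and converge to $b$ in this sense.

\subsection{Non-degenerate fields and solution sets}

Put $G=(1-\Delta)^{-1}$. This operator maps $L^\infty(\T)$ boundedly into $C^1(\T)$.

\begin{definition}\label{def:nondeg}
Let $H\in(0,1]$. A continuous centered Gaussian field $Z$ on $\T$ is \emph{$H$-non-degenerate} if there is $c>0$ such that
\[
E\scalar{Z,\psi}^2\ge c\,\scalar{\psi,G^{H+d/2}\psi}\qquad\text{for all }\psi\in C^\infty(\T).
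\]
\end{definition}

For a stationary field this says that the spectral density is at least $c(1+|n|)^{-d-2H}$, which is the standard sufficient condition for strong local nondeterminism \cite{Xiao}. We assume neither stationarity nor an upper bound.

With $\xi=(1-\Delta)Z$, equation \eqref{eq:intro} becomes $u=Z+Gb(u)$. For a bounded Borel function $b$ we set
\[
\Sol(b):=\{u\in C(\T)\mid u=Z+Gb(u)\}.
\]
This set is defined path by path, and no measurability is imposed on its elements. For smooth $b$ it is non-empty and compact by Schauder's theorem, and it depends upper semicontinuously on $Z$. It is therefore a random element of the complete separable metric space of non-empty compact subsets of $C(\T)$, equipped with the Hausdorff distance $d_{\mathcal H}$.

\section{Main results}\label{sec:main}

\subsection{Regularization by noise}

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $H\in(0,1]$, let $Z$ be $H$-non-degenerate, and let $\alpha>\alpha_*$ with $\alpha_*$ as in \eqref{eq:alphastar}. For every $b\in C^\alpha$ there is a random set $\cS(b)\subset C(\T)$, measurable with respect to $Z$, with the following properties.
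\begin{enumerate}[i)]
\item Almost surely, $\cS(b)$ is finite and $\#\cS(b)$ is odd.
\item If $b\in C^\alpha$ is a bounded continuous function, then $\cS(b)=\Sol(b)$ almost surely.
\item If $b_n\rightharpoonup b$ in $C^\alpha$, then $d_{\mathcal H}(\cS(b_n),\cS(b))\to0$ in probability and $P(\#\cS(b_n)=\#\cS(b))\to1$.
\end{enumerate}
\end{theorem}

Properties ii) and iii) determine $\cS(b)$ up to null sets. Since $\cS(0)=\{Z\}$, they also give uniqueness for small drifts.

\begin{corollary}\label{cor:unique}
In the setting of Theorem \ref{thm:main}, for every $\eta>0$ there is $\delta>0$ such that $P(\#\cS(b)=1)\ge1-\eta$ whenever $\norm b_{C^\alpha}\le\delta$.
\end{corollary}

\begin{remark}
One cannot ask for a single solution in general. For $b=2\tanh$ and $Z=0$ there are three non-degenerate constant solutions. They persist when $\norm Z$ is small, which has positive probability.
\end{remark}

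\subsection{Optimality}

\begin{theorem}\label{thm:opt}
Let $H\in(0,1]$ and $\alpha<-1/H$. There are smooth drifts $b_N$ with $\norm{b_N}_{C^\alpha}\to0$ and the following property. If $Z:\T\to\R$ is Hölder continuous of every order below $H$, then for all large $N$ the set $\Sol(b_N)$ contains $Z$ and also a function $u_N$ with $\norm{u_N}\ge\log N$.
\end{theorem}

Thus $\alpha_*$ is optimal in Theorem \ref{thm:main} and in Corollary \ref{cor:unique} whenever $d\ge2+2H$. This covers all $d\ge4$, and $d=3$ with $H\le\frac12$. We do not prove optimality when $d<2+2H$, and we do not treat $\alpha=\alpha_*$.

\subsection{White noise}

\begin{theorem}\label{thm:WN}
Let $\xi$ be white noise and $Z=G\xi$. Then Theorem \ref{thm:main} applies for $\alpha>0$ if $d=2$, and for $\alpha>-2$ if $d=3$. If $d=3$ and $b$ is a bounded Borel function, then $\cS(b)=\Sol(b)$ almost surely.
\end{theorem}

Together, these statements give Theorem \ref{thm:intro}.

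\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The proof has three parts.
\begin{enumerate}
\item We construct effective forces at all small scales, with bounds that depend on $b$ only through $\norm b_{C^\alpha}$ (Sections \ref{sec:frozen} and \ref{sec:step}).
\item We show that they reduce the equation to a finite-dimensional one (Section \ref{sec:reduction}).
\item We pass to the limit in the reduced equation (Section \ref{sec:limit}).
\end{enumerate}

\subsection{Scales and layers}

By decreasing $\alpha$ we may assume $\alpha<1$. Fix $K>0$. Until Section \ref{sec:limit}, $b$ is a smooth drift with $\norm b_{C^\alpha}\le K$, and $B$ is an antiderivative of $b$. Put
\[
\rho=\max\{0,-H\alpha\}+2\epsilon,\qquad \lambda=H(1-\alpha)+2\epsilon,\qquad \mu=2-2\rho-\epsilon,
\]
where $\epsilon>0$ is so small that
\begin{equation}\label{eq:param}
\rho+2\epsilon<1,\qquad \lambda+2\epsilon<\min\{2,d/2\},\qquad \mu-2H>3\epsilon-\lambda .
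\end{equation}
This is possible because the inequalities hold at $\epsilon=0$. Indeed, $\alpha>-1/H$ gives $\rho<1$ and $\lambda<1+H$, and $\alpha>1-\frac d{2H}$ gives $\lambda<d/2$. Moreover, $\mu-2H+\lambda$ equals $2-\lambda$ for $\alpha<0$ and $2-2H+\lambda$ for $\alpha\ge0$. Note that \eqref{eq:param} implies $\mu>0$.

Next fix $\kappa>0$ with $(2d+3)\kappa<\epsilon^2$ and $2\kappa<H$. The proof of Lemma \ref{lem:frozen} also requires $\kappa$ to be small in terms of $d,H,\alpha,\epsilon$. Set
\[
M=3/\epsilon,\qquad \theta=\frac{\kappa\epsilon}{2d+2},\qquad m=\frac{2(2M+d+10)}{\theta},
\]
and fix a Daubechies scaling function of order $q>m+2$, as in Appendix \ref{app:wavelets}. Our scales are $r_k=2^{-n_k}$, where $n_0$ is large and $n_{k+1}=\lceil(1+\kappa)n_k\rceil$. When $k$ is fixed we abbreviate
\[
r=r_k,\qquad s=r_{k+1},\qquad L=r/s\in[r^{-\kappa},2r^{-\kappa}],\qquad \ell=r^{-\theta}.
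\]
The constants in $\lesssim$, $O(\cdot)$ and $o(\cdot)$ may depend on the quantities fixed so far and on the constant in Definition \ref{def:nondeg}, but not on $b$ or $k$. The symbol $o(\cdot)$ refers to $k\to\infty$, and all statements are made for $k$ large in terms of the same quantities. Our choices give $s\ge r^2$ and
\begin{equation}\label{eq:scales}
L^{2d+3}r^{\epsilon^2}=o(1),\qquad Lr^H=o(1),\qquad \ell^{2d+1}=o(L^\epsilon),\qquad \ell^{-m}\le s^{2M+d+10}.
\end{equation}

Let $\Lambda_k\subset\T$ be the grid of mesh $r_k$. The scaling functions $\phi_{k,x}$, $x\in\Lambda_k$, are uniformly bounded and supported within $O(r_k)$ of $x$. They satisfy
\[
\scalar{\phi_{k,x},\phi_{k,y}}=r_k^d\delta_{xy},\qquad \sum_x\phi_{k,x}=1 .
\]
Their spans $V_k$ increase with $k$, and $P_k$ is the orthogonal projection onto $V_k$. The coefficients $w_x=r_k^{-d}\scalar{w,\phi_{k,x}}$ of $w\in V_k$ satisfy $\max_x|w_x|\asymp\norm w$. We will work on the balls
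\[
Q_k=\{w\in V_k\mid\norm w\le r_k^{-3}\}.
\]

To measure locality we use the weighted norms
\[
\norm h_{x,k}=\sup_y|h(y)|\,(1+|x-y|/r_k)^{-m}.
\]
For a linear map $A$ between spaces of functions on $\T$, let $\wnorm A_k$ be the least constant such that $|Ah(x)|\le\wnorm A_k\norm h_{x,k}$ for all $x$ and $h$. The triangle inequality gives $\norm{Ah}_{x,k}\le\wnorm A_k\norm h_{x,k}$, so this norm is submultiplicative. Also $\norm A\le\wnorm A_k\le\wnorm A_{k+1}$. By Lemma \ref{lem:wavelet},
\begin{equation}\label{eq:green}
\wnorm{P_k}_k\lesssim1,\qquad \wnorm{G-P_kGP_k}_k\lesssim r_k^2 .
\end{equation}

Finally we split the noise into layers. With independent standard Gaussians $g_{k,x}$, set
\[
Z_k=\sigma r_k^H\sum_{x\in\Lambda_k}g_{k,x}\phi_{k,x},\qquad Z_{\le k}=\sum_{j\le k}Z_j .
\]
The series $\sum_kZ_k$ converges uniformly almost surely. By Lemma \ref{lem:wavelet} and Definition \ref{def:nondeg}, its covariance is dominated by that of $Z$ if the constant $\sigma>0$ is small. Let $f$ be an independent centered Gaussian field whose covariance is the difference. Then $f+\sum_kZ_k$ has the law of $Z$, and in particular $f$ has a continuous version. The theorem concerns only functions of $Z$, so we may assume
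\[
Z=f+\sum_kZ_k,\qquad\text{and we write}\qquad f_k=Z-Z_{\le k}.
\]

\subsection{The frozen germ}\label{sec:frozen}

We first ignore the response of the solution on scales below $r_k$. For $w\in V_k$ define
\[
U_k^0(w)=\int_{\T}B(f_k+w),\qquad F^0_k(w)=\nabla U^0_k(w)=P_k\,b(f_k+w).
\]
All gradients are taken with respect to $\scalar{\cdot,\cdot}$. We begin with a single frequency.

\begin{lemma}\label{lem:onefreq}
For large $N$, let $j=j(N)$ be the largest index with $r_j^H\ge N^{\kappa-1}$. Let $h:\R\to\mathbb C$ satisfy $\norm h\le1$ and have Fourier support in $\{N/2\le|\tau|\le2N\}$. Let $\psi$ satisfy $\norm\psi\le1$ and be supported in a ball of radius $\varrho\ge r_j$. Then for every deterministic $w\in C(\T)$ and $t\ge1$,
\[
P\Big(|\scalar{\psi,h(w+Z_j)}|>Ct\,\varrho^{d/2}N^{-(1-2\kappa)\frac d{2H}}\Big)\le Ce^{-t^2}.
\]
\end{lemma}

\begin{proof}
Since $\sum_x\phi_{j,x}=1$ and only $O(1)$ terms are non-zero at each point, $Z_j(y)$ has variance $\gtrsim r_j^{2H}$. The heat semigroup satisfies $\norm{e^{t'\partial^2}h}\lesssim e^{-ct'N^2}$ for $t'>0$ \cite[Lemma 2.4]{BCD}. Hence the expectation of $\scalar{\psi,h(w+Z_j)}$ is $O(e^{-cN^{2\kappa}})=O(r_j^d)$.

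Cut the integral into $O((\varrho/r_j)^d)$ integrals over cubes of side $r_j$. These are bounded by $r_j^d$ and fall into $O(1)$ classes of independent variables. By Lemma \ref{lem:hoeffding}, the deviation from the mean exceeds $Ct(\varrho r_j)^{d/2}$ with probability at most $Ce^{-t^2}$. Finally, maximality of $j$ gives $r_j\lesssim r_{j+1}^{1/(1+\kappa)}\le N^{-(1-2\kappa)/H}$.
\end{proof}

\begin{lemma}\label{lem:frozen}
With probability at least $1-r_k$,
\begin{equation}\label{eq:frozen}
\norm{F^0_k(w)}\le r_k^{\epsilon-\rho}\quad\text{and}\quad\norm{DF_k^0(w)}\le r_k^{\epsilon-\lambda}\qquad\text{for all }w\in2Q_k .
\end{equation}
Moreover, along a sequence of smooth drifts that converges in the sense of $\rightharpoonup$, the maps $F_k^0$ are Cauchy in probability in $C(Q_k,V_k)$.
\end{lemma}

\begin{proof}
Let $F^{(N)}(w)=P_kb^{(N)}(f_k+w)$. By Bernstein's inequality we always have
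\begin{equation}\label{eq:trivial}
\norm{F^{(N)}(w)}+N^{-1}\norm{DF^{(N)}(w)}\lesssim N^{-\alpha}.
\end{equation}
Now let $N>N_k:=r_{k+1}^{-H/(1-\kappa)}$, so that $j(N)>k$. Condition on $f$ and on all layers except $Z_{j(N)}$. Apply Lemma \ref{lem:onefreq} with $t=N^\kappa$ to suitable multiples of $h=b^{(N)}$, of $h=(b^{(N)})'$, and of $\psi=\phi_{k,x}\phi_{k,y}$.

Each of these integrals depends on $O(1)$ coefficients of $w$, with Lipschitz constant $O(N)$. The number of pairs $x,y$ and the range of the coefficients are polynomial in $N$. A union bound over a net of polynomial size therefore shows that, outside an event of probability $O(e^{-N^\kappa})$,
\begin{equation}\label{eq:highfreq}
\norm{F^{(N)}(w)}+N^{-1}\norm{DF^{(N)}(w)}\lesssim r^{-d/2}N^{-\alpha-\frac d{2H}+\kappa(1+d/H)}\qquad\text{for all }w\in2Q_k.
\end{equation}
Since $1-\alpha-\frac d{2H}<0$, both bounds are summable over dyadic $N$ when $\kappa$ is small. We use \eqref{eq:trivial} for $N\le N_k$ and \eqref{eq:highfreq} for $N>N_k$. As $N_k\asymp r^{-H(1+\kappa)/(1-\kappa)}$, we get
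\[
\norm{F_k^0}\lesssim r^{\min\{0,H\alpha\}-c_1\kappa},\qquad \norm{DF_k^0}\lesssim r^{H(\alpha-1)-c_1\kappa},
\]
where $c_1$ depends only on $d,H,\alpha$. This gives \eqref{eq:frozen} if $c_1\kappa<\epsilon$.

For the last claim, each $F^{(N)}$ converges uniformly on $Q_k$ along the sequence. The tail of the sum over $N$ is small in probability, uniformly in the drift, by \eqref{eq:highfreq}.
\end{proof}

\subsection{One step of nonlinear reconstruction}\label{sec:step}

The following conditions replace coherence in our setting. They use the modulus
\[
\omega_k(t)=(r_k^{-H}t+r_k^M)^\epsilon,\qquad\text{for which}\quad\omega_k(0)=r_k^3 .
\]

\begin{definition}\label{def:adm}
Let $U\in C^2(Q_k)$, $F=\nabla U$ and $R=U-U_k^0$. We call $U$ \emph{admissible at level $k$} if for all $w,w'\in Q_k$:
\begin{enumerate}
\item[(A)] $\norm{F(w)}\le r_k^{-\rho}$ and $\norm{DF(w)}\le r_k^{-\lambda}$;
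\item[(B)] $\wnorm{DF(w)}_k\le r_k^{-2}$;
\item[(C)] $\norm{DF(w)-DF(w')}\le r_k^{-\lambda}\omega_k(\norm{w-w'})$;
\item[(D)] $|R(w)|\le r_k^\mu$, and $|R(w)-R(w')|\le r_k^{d+\mu}$ if $w$ and $w'$ differ in only one coefficient.
\end{enumerate}
\end{definition}

In this subsection $f_{k+1}$ is deterministic, and $\tilde U$ is a deterministic function that is admissible at level $k+1$. Its gradient is $\tilde F$ and its remainder is $\tilde R$. The only randomness comes from the vector $g=(g_{k+1,y})_y$ that defines $Z_{k+1}$. We will construct an admissible function at level $k$. The symmetric operator
\[
\Gamma=P_{k+1}GP_{k+1}-P_kGP_k
\]
maps into $V_{k+1}$ and satisfies $\wnorm\Gamma_k\lesssim r^2$ by \eqref{eq:green}. We start with the deterministic part of the step.

\begin{lemma}\label{lem:det}
For $p\in\frac12Q_{k+1}$ there is a unique $\zeta(p)$ with $p+\zeta(p)\in Q_{k+1}$ and $\zeta(p)=\Gamma\tilde F(p+\zeta(p))$. The map $\zeta$ is $C^1$ and
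\begin{equation}\label{eq:zeta}
\norm\zeta\le r^{H+\epsilon},\qquad\norm{D\zeta}\le r^\epsilon,\qquad\wnorm{D\zeta}_k\le1 .
\end{equation}
Suppose $\norm g\le L$. For $w\in2Q_k$ and $p=w+Z_{k+1}$, define
\begin{equation}\label{eq:defU}
\Phi(w)=p+\zeta(p),\qquad U(w)=\tilde U(\Phi(w))-\tfrac12\scalar{\tilde F(\Phi(w)),\zeta(p)} .
\end{equation}
Then $F=\nabla U=P_k\tilde F\circ\Phi$ and $\norm{DF}\lesssim s^{-\lambda}$, and {\upshape(B)} and {\upshape(D)} hold on $2Q_k$. With $A=D\tilde F(\Phi(w))$ and $A'=D\tilde F(\Phi(w'))$, we have
\begin{equation}\label{eq:resolvent}
DF(w')-DF(w)=P_k(A'-A)+O(r^\epsilon\norm{A'-A})\qquad\text{on }V_k.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:param} and \eqref{eq:scales}, $r^2s^{-\rho}=o(r^{H+\epsilon})$ and $r^2s^{-\lambda}=o(r^\epsilon)$. So (A) shows that $z\mapsto p+\Gamma\tilde F(z)$ is a contraction of $Q_{k+1}$. This gives $\zeta$ and the first two bounds in \eqref{eq:zeta}, with $D\zeta=\Gamma(1-A\Gamma)^{-1}A$.

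For the weighted bound, fix $x$ and split $h\in V_{k+1}$ as $h'+h''$, where $h'$ has the coefficients at the sites within distance $r$ of $x$. Then $\norm{h'}\lesssim\norm h_{x,k}$. Since $h''$ vanishes within distance $r/2$ of $x$, also $\norm{h''}_{x,k+1}\lesssim L^{-m}\norm h_{x,k}$. Hence (A) and (B) give
\begin{equation}\label{eq:reweight}
\wnorm{D\tilde F}_k\lesssim s^{-\lambda}+L^{-m}s^{-2}=o(r^{-2}).
\end{equation}
A Neumann series now gives the last bound in \eqref{eq:zeta}.

With $y=\tilde F(\Phi(w))$ we have $U=\tilde U(p+\Gamma y)-\frac12\scalar{y,\Gamma y}$. When we differentiate, the terms that contain the derivative of $y$ cancel, because $\Gamma$ is symmetric. Thus $F=P_ky$ and $DF=P_k(1-A\Gamma)^{-1}A$. This gives $\norm{DF}\lesssim s^{-\lambda}$, and with \eqref{eq:reweight} it gives (B). It also gives \eqref{eq:resolvent}, since
\[
(1-A'\Gamma)^{-1}A'-(1-A\Gamma)^{-1}A=(1-A'\Gamma)^{-1}(A'-A)(1-\Gamma A)^{-1}.
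\]

It remains to prove (D). Since $U^0_k(w)=U^0_{k+1}(p)$, we have
\[
R(w)=\tilde R(p)+\int_{\T}\mathcal E(p),\qquad \mathcal E(p)=\zeta(p)\Big(\int_0^1\tilde F(p+t\zeta(p))\,dt-\tfrac12\tilde F(p+\zeta(p))\Big).
\]
Here $\norm{\mathcal E}\lesssim r^2s^{-2\rho}\le L^2r^{\mu+\epsilon}$, so $|R|\lesssim s^\mu+L^2r^{\mu+\epsilon}=o(r^\mu)$.

Now let $w,w'$ differ only in the coefficient at $x$. Then $p,p'$ differ in $O(L^d)$ coefficients. We change these one at a time. All intermediate points have norm $O(r^{-3})$ and lie in $Q_{k+1}$, so
\[
|\tilde R(p)-\tilde R(p')|\lesssim L^ds^{d+\mu}=L^{-\mu}r^{d+\mu}=o(r^{d+\mu}).
\]
By \eqref{eq:zeta} and \eqref{eq:reweight}, $|\mathcal E(p)-\mathcal E(p')|(y)\lesssim s^{-\rho}\norm{p-p'}_{y,k}$. This is $O(s^{-4}\ell^{-m})$ for $|y-x|>\ell r$. Therefore
\[
\int_{\T}|\mathcal E(p)-\mathcal E(p')|\lesssim(\ell r)^dL^2r^{\mu+\epsilon}+s^{-4}\ell^{-m}=o(r^{d+\mu}).\qedhere
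\]
\end{proof}

Condition (C) needs stochastic cancellations. To prepare for them, we show that $D\tilde F(z)$ depends almost locally on $z$. We call an error \emph{negligible} if it is $O(s^{3-\lambda})$. Such an error is $o(r^{-\lambda}\omega_k(0))$, because $\lambda<2$.

\begin{lemma}\label{lem:local}
Let $z,z'\in\frac12Q_{k+1}$, let $v,v'\in V_{k+1}$ have norm $O(1)$, and let $y\in\T$. If
\[
\norm{z-z'}_{y,k+1}+\norm{v-v'}_{y,k+1}\lesssim s^{2M+4},
\]
then $(D\tilde F(z)v-D\tilde F(z')v')(y)$ is negligible. This applies in particular if $z=z'$ and $v=v'$ within distance $\ell s/2$ of $y$.
\end{lemma}

\begin{proof}
Let $t=s^{H+M}$. By (C), $D\tilde F(z)v$ differs from $t^{-1}(\tilde F(z+tv)-\tilde F(z))$ by a negligible error, and the same holds for $z',v'$. By (B), the two difference quotients differ at $y$ by $O(t^{-1}s^{-2}s^{2M+4})=O(s^3)$. The last assertion follows from $s^{-3}\ell^{-m}\le s^{2M+4}$.
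\end{proof}

Consider tuples $a=(x,w,h,v)$ with $x\in\Lambda_k$ and $w,h,v\in V_k$, where $\norm w,\norm h\lesssim r^{-3}$ and $\norm v\lesssim1$. For $p\in V_{k+1}$ with $\norm p\le1$, put
\[
X_a(p)=r^{-d}\scalar{\phi_{k,x},\,(D\tilde F(w+h+p)-D\tilde F(w+p))v}.
\]
The next lemma is the central estimate. It gives a gain of $d/2$ although the argument of $X_a$ anticipates.

\begin{lemma}\label{lem:cancel}
There is a deterministic sequence $\delta_k\to0$ such that for every fixed $a$,
\[
P\Big(\norm g\le L,\ \ |X_a(Z_{k+1}+\zeta(w+Z_{k+1}))|>\delta_k\,r^{-\lambda}\omega_k(\norm h)\Big)\le\exp(-\ell^{2d+1}).
\]
\end{lemma}

\begin{proof}
Write $\iota g=\sigma s^H\sum_yg_y\phi_{k+1,y}$, so that $Z_{k+1}=\iota g$, and put $W=r^{-\lambda}\omega_k(\norm h)$. Note that
\begin{equation}\label{eq:modulus}
s^{-\lambda}\omega_{k+1}(\norm h)\le L^{\lambda+\epsilon}W .
\end{equation}

\emph{Step 1: localization.} Let $I_0$ be the set of $y\in\Lambda_{k+1}$ for which $\supp\phi_{k+1,y}$ meets $\supp\phi_{k,x}$. Let $I$ be the set of sites within distance $\ell s$ of $I_0$. Then $\#I\lesssim L^d$. Let $g^y$ be the vector $g$ with all entries at distance more than $\ell s$ from $y$ set to zero. Define
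\[
Y(g_I)=\sum_{y\in I_0}c_y\Big[\big(D\tilde F(w+h+\iota g^y)-D\tilde F(w+\iota g^y)\big)v\Big]_y,\qquad c_y=r^{-d}\scalar{\phi_{k,x},\phi_{k+1,y}}=O(L^{-d}),
\]
where $[\cdot]_y$ denotes a coefficient in $V_{k+1}$. By Lemma \ref{lem:local},
\begin{equation}\label{eq:XY}
X_a(\iota g)-Y(g_I)\ \text{ is negligible whenever }\norm g\le3L .
\end{equation}

Let $\gamma$ be the standard Gaussian density on $\R^I$. Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. Let $\nu$ be the probability density proportional to $\gamma(g)\prod_y\chi(g_y/L)$. It is a product density, and $\nu\ge\gamma$ on $[-2L,2L]^I$. Each of its partial derivatives of order at most three has $L^1$ norm $O(1)$. In Steps 2 and 3 we study $Y$ under $\nu$.

\emph{Step 2: the fluctuation.} By (C) and \eqref{eq:modulus}, each term of $Y$ is $O(L^{-d}L^{\lambda+\epsilon}W)$. Terms whose sites are pairwise more than $2\ell s$ apart are independent, so the terms fall into $O(\ell^d)$ classes of independent variables. We apply Lemma \ref{lem:hoeffding} with $t=\ell^{d+1}$. Outside a set of $\nu$-measure at most $\frac12\exp(-\ell^{2d+1})$,
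\[
|Y-E_\nu Y|\lesssim\ell^{2d+1}L^{\lambda+\epsilon-d/2}\,W=o(W).
\]
The last equality uses $\lambda+2\epsilon<d/2$ and \eqref{eq:scales}.

\emph{Step 3: the mean.} Let $V^I$ be the span of the $\phi_{k+1,y}$ with $y\in I$. It contains $\phi_{k,x}$. Let $h^I,v^I\in V^I$ be obtained from $h,v$ by keeping only the level $k+1$ coefficients in $I$. For $z\in V^I$ with $\norm z\lesssim r^{-3}$, set
\[
\Psi(z)=\int_{\R^I}\tilde U(w+z+\iota g)\,\nu(g)\,dg .
\]
By \eqref{eq:XY} and Lemma \ref{lem:local}, up to a negligible error,
\begin{equation}\label{eq:mean}
E_\nu Y=r^{-d}\big(D^2\Psi(h^I)-D^2\Psi(0)\big)(\phi_{k,x},v^I).
\end{equation}
We claim that the partial derivatives of $\Psi$ with respect to the coefficients of $z$ satisfy
\begin{equation}\label{eq:Psi}
|\partial^2\Psi|\lesssim s^{d+\epsilon-\lambda},\qquad|\partial^3\Psi|\lesssim s^{d+\epsilon-\lambda-H},
\end{equation}
provided that \eqref{eq:frozen} holds at level $k+1$. \emph{We assume this of the deterministic function $f_{k+1}$, both in this lemma and in Lemma \ref{lem:step}.}

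To prove the claim, split $\tilde U=U^0_{k+1}+\tilde R$. Any derivative can be moved onto $\nu$ at the cost of a factor $O(s^{-H})$. For $U^0_{k+1}$ we keep two derivatives on the function and use \eqref{eq:frozen}. For $\tilde R$ we move all $j\in\{2,3\}$ derivatives onto $\nu$. If $g_y$ is one of the differentiated variables, the resulting derivative of $\nu$ has integral zero in $g_y$. We may therefore subtract from $\tilde R$ its value at $g_y=0$, and (D) gives the bound $s^{d+\mu-jH}$. Since $\mu-2H>\epsilon-\lambda$, this proves \eqref{eq:Psi}.

The right-hand side of \eqref{eq:mean} is a sum over $O(L^{2d})$ pairs of sites. By \eqref{eq:Psi} it is bounded by a constant times
\[
r^{-d}L^{2d}s^{d+\epsilon-\lambda}\min\{1,L^ds^{-H}\norm h\}\le L^{2d+3}r^\epsilon W=o(W).
\]
Together with Step 2, this shows that $|Y|=o(W)$ outside a set $\mathcal N\subset\R^I$ with $\nu(\mathcal N)\le\frac12\exp(-\ell^{2d+1})$.

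\emph{Step 4: the anticipating shift.} We return to the Gaussian vector $g$. Fix its entries outside $I$, with values in $[-L,L]$. On the cube $[-L,L]^I$ consider
\[
T(g_I)=g_I+\big(\iota^{-1}\zeta(w+\iota g)\big)_I .
\]
By \eqref{eq:zeta}, $\norm{T-\mathrm{id}}\lesssim Lr^\epsilon$ and $\norm{DT-1}\lesssim r^\epsilon$. So $T$ is injective and maps the cube into $[-2L,2L]^I$. Moreover,
\[
|\det DT|\ge(1-Cr^\epsilon)^{\#I}=1-o(1),\qquad\Big|\log\frac{\gamma(Tg_I)}{\gamma(g_I)}\Big|\lesssim L^{d+2}r^\epsilon=o(1).
\]
The change of variables formula now gives
\[
\int_{[-L,L]^I}1_{\mathcal N}(Tg_I)\,\gamma(g_I)\,dg_I\le2\int_{\mathcal N\cap[-2L,2L]^I}\gamma\le2\nu(\mathcal N).
\]
By \eqref{eq:XY}, $X_a(Z_{k+1}+\zeta(w+Z_{k+1}))$ equals $Y(Tg_I)$ up to a negligible error. Integrating over the entries outside $I$ finishes the proof.
\end{proof}

We now make this estimate uniform in $a$ and close the induction.

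\begin{lemma}\label{lem:step}
Suppose that \eqref{eq:frozen} holds at level $k+1$. With probability at least $1-r$, we have $\norm g\le L$ and the function $U$ of \eqref{eq:defU} satisfies {\upshape(C)} on $2Q_k$. On this event, $U$ is admissible at level $k$ whenever \eqref{eq:frozen} holds at level $k$.
\end{lemma}

\begin{proof}
The event $\norm g>L$ has probability at most $2s^{-d}e^{-L^2/2}$. Assume that it does not occur.

Let $a=(x,w,h,v)$ with $w,w+h\in2Q_k$ and $\norm v\le1$. Define $a^\circ$ as follows: set the coefficients of $w,h,v$ at distance more than $\ell r$ from $x$ to zero, and round the others towards zero to multiples of $s^{2M+4}$. Then $\norm{h^\circ}\lesssim\norm h$, and each of the three functions changes by $O(s^{2M+4})$ in $\norm\cdot_{x,k}$. By \eqref{eq:zeta}, so does $\zeta(w+Z_{k+1})$. For $y\in\supp\phi_{k,x}$ we have $\norm\cdot_{y,k+1}\lesssim\norm\cdot_{x,k}$. So by Lemma \ref{lem:local}, passing from $a$ to $a^\circ$ changes $X_a(Z_{k+1}+\zeta(w+Z_{k+1}))$ by a negligible amount.

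There are at most $\exp(C\ell^d\log\frac1r)\le\exp(\ell^{d+1})$ tuples $a^\circ$. Lemma \ref{lem:cancel} and a union bound show that, with probability at least $1-r$,
\[
\norm{P_k\big(D\tilde F(\Phi(w)+h)-D\tilde F(\Phi(w))\big)}_{V_k\to V_k}=o(W),\qquad W=r^{-\lambda}\omega_k(\norm h),
\]
simultaneously for all $w$ and $h$. Put $w'=w+h$. By \eqref{eq:zeta}, $\norm{\Phi(w')-\Phi(w)-h}\le r^\epsilon\norm h$. Hence
\[
\norm{D\tilde F(\Phi(w'))-D\tilde F(\Phi(w)+h)}\le s^{-\lambda}\omega_{k+1}(r^\epsilon\norm h)\le L^\lambda\max\{Lr^\epsilon,L^{-M}\}^\epsilon\,W=o(W).
\]
By \eqref{eq:modulus}, the error term in \eqref{eq:resolvent} is $O(r^\epsilon L^{\lambda+\epsilon}W)=o(W)$ as well. This proves (C) on $2Q_k$.

In view of Lemma \ref{lem:det}, only (A) is left. Let $w\in Q_k$, $x\in\Lambda_k$, $\norm v\le1$ and $t=r^{H+\epsilon}$. By (C),
\[
U(w+t\phi_{k,x}+tv)-U(w+t\phi_{k,x})-U(w+tv)+U(w)=t^2r^d\big([DF(w)v]_x+O(r^{\epsilon^2-\lambda})\big).
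\]
By \eqref{eq:frozen} and (D), the left-hand side is $O(t^2r^{d+\epsilon-\lambda}+r^{d+\mu})$. Using \eqref{eq:param}, we obtain
\[
\norm{DF(w)}\lesssim r^{\epsilon^2-\lambda}+r^{\mu-2H-2\epsilon}=o(r^{-\lambda}).
\]
In the same way we estimate $U(w+t\phi_{k,x})-U(w)$ with $t=r^{\lambda-\rho+\epsilon}$, using $\norm{DF}\lesssim s^{-\lambda}$. This gives
\[
\norm{F(w)}\lesssim r^{\epsilon-\rho}+r^\mu/t+ts^{-\lambda}\le r^{-\rho}\big(r^\epsilon+r^{2-\lambda-2\epsilon}+L^2r^\epsilon\big)=o(r^{-\rho}).\qedhere
\]
\end{proof}

\subsection{Reduction to finitely many unknowns}\label{sec:reduction}

The induction starts at a level $J$ that is large in terms of the smooth drift $b$. For the first step we let the index $J+1$ stand for the original equation. That is, we replace $V_{J+1}$ and $Q_{J+1}$ by $C(\T)$, the projection $P_{J+1}$ by the identity, and $Z_{J+1}$ by $f_J$. We take
\[
U_{J+1}(p)=\int_{\T} B(p),\qquad F_{J+1}(p)=b(p),\qquad \Gamma=G-P_JGP_J .
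\]
The derivative of $F_{J+1}$ is a multiplication operator. Its weighted norm is at most $\norm{b'}$ and its Lipschitz constant is at most $\norm{b''}$. So the construction and the proof of Lemma \ref{lem:det} apply, with $\tilde R=0$ and with no condition on $f_J$. They produce a function $U_J$ for which $\norm{F_J}$, $\wnorm{DF_J}_J$ and the Lipschitz constant of $DF_J$ are bounded by a constant $C_b$. The two quantities in (D) are bounded by $C_br_J^2$ and $C_b\ell^dr_J^{d+2}$. Since $\rho,\lambda>0$ and $\mu<2-\epsilon$, there is a deterministic $J(b)$ such that for all $J\ge J(b)$ the function $U_J$ is admissible, \eqref{eq:zeta} holds, and $\norm b+\norm{b'}\le r_J^{-1}$.

Fix such a $J$ and let $\Omega_J$ be the whole probability space. For $k<J$, let $\Omega_k$ be the event that $\Omega_{k+1}$ occurs, that $\max_y|g_{k+1,y}|\le r_k/r_{k+1}$, and that the function $U_k$ obtained from $U_{k+1}$ by \eqref{eq:defU} is admissible. We write $F_k,\Phi_k,\Gamma_k$ for the objects of this step. Both $\Omega_k$ and $U_k$ are determined by $f$ and the layers $Z_j$ with $j>k$. We can therefore apply Lemma \ref{lem:step} conditionally on $f$ and the layers with $j>k+1$. Together with Lemma \ref{lem:frozen} at levels $k$ and $k+1$, it gives $P(\Omega_{k+1}\setminus\Omega_k)\le3r_k$. Hence
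\begin{equation}\label{eq:good}
P(\Omega_k)\ge1-3\sum_{j\ge k}r_j,\qquad\text{uniformly in $b$ and $J$.}
\end{equation}

On $\Omega_k$ we define the \emph{reconstruction map} and the \emph{reduced equation} by
\[
\cR_k=\Phi_J\circ\dots\circ\Phi_k:Q_k\to C(\T),\qquad\Theta_k(w):=w-P_kGF_k(w)=Z_{\le k}.
\]
By \eqref{eq:zeta},
\begin{equation}\label{eq:bilip}
\tfrac12\norm{w-w'}\le\norm{\cR_kw-\cR_kw'}\le2\norm{w-w'},\qquad\norm{\cR_kw-w-f_k}\lesssim r_k^H .
\end{equation}
The next lemma shows that the reduction loses no solutions. It allows an arbitrary anticipating error term, which we need for property ii).

\begin{lemma}\label{lem:reduction}
Suppose that $\Omega_k$ occurs and that $\sup_j\norm{Z_{\le j}}\le r_k^{-1}$.
\begin{enumerate}[i)]
\item If $u=Z+G(b(u)+e)$ with $\norm e\le r_k^{-1}$, then there is $w\in\frac12Q_k$ such that for all $k\le i\le J$,
\[
\norm{\Theta_k(w)-Z_{\le k}}+\norm{u-\cR_kw}\lesssim r_i^{-d}\norm e_{L^1}+r_i^\epsilon\norm e .
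\]
\item $\cR_k$ maps the solutions $w\in Q_k$ of the reduced equation bijectively onto $\Sol(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=b(u)+e$, $w_{J+1}=u$ and $e_{J+1}=e$. For $k\le j\le J$ put
\[
w_j=Z_{\le j}+P_jGP_jy,\qquad e_j=P_jy-F_j(w_j).
\]
We show by downward induction that $w_j\in\frac12Q_j$, so that $e_j$ is defined, and that $\norm{e_j}\le C_0\norm e$ with $C_0=2\sup_l\norm{P_l}$.

Assume this for all indices above $j$. Then $P_{j+1}y=F_{j+1}(w_{j+1})+e_{j+1}$ has norm $O(r_j^{-2})$, so $w_j\in\frac12Q_j$. Moreover,
\[
w_{j+1}=w_j+Z_{j+1}+\Gamma_j\big(F_{j+1}(w_{j+1})+e_{j+1}\big).
\]
The point $\Phi_j(w_j)$ solves the same contractive equation without $e_{j+1}$. Therefore
\begin{equation}\label{eq:shadow}
\norm{w_{j+1}-\Phi_j(w_j)}\lesssim r_j^2\norm{e_{j+1}} .
\end{equation}
It follows that $d_j:=F_{j+1}(w_{j+1})-F_{j+1}(\Phi_j(w_j))$ satisfies $\norm{d_j}\le r_j^\epsilon\norm{e_{j+1}}$. Since the spaces $V_j$ are nested,
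\[
e_j=P_j(e_{j+1}+d_j)=P_j\Big(e+\sum_{l\ge j}d_l\Big).
\]
This closes the induction, because $C_0\sum_{l\ge k}r_l^\epsilon\le1$.

The same formula gives $\norm{e_i}\lesssim r_i^{-d}\norm e_{L^1}+r_i^\epsilon\norm e$. The same induction, started at level $i$, gives $\norm{e_j}\le C_0\norm{e_i}$ for $j\le i$. Now $\Theta_k(w_k)-Z_{\le k}=P_kGe_k$. By \eqref{eq:bilip} and \eqref{eq:shadow},
\[
\norm{u-\cR_kw_k}\lesssim\sum_jr_j^2\norm{e_{j+1}}\lesssim\norm{e_i}+r_i^2\norm e .
\]
This proves i).

If $w$ solves the reduced equation at level $j$, then $z=\Phi_j(w)$ satisfies
\[
z=Z_{\le j}+Z_{j+1}+(P_jGP_j+\Gamma_j)F_{j+1}(z),
\]
which is the equation at level $j+1$. So $\cR_k$ maps solutions to solutions. It is injective by \eqref{eq:bilip}, and it is onto by i) with $e=0$.
\end{proof}

\subsection{Convergence of the solution sets}\label{sec:limit}

Now let $b\in C^\alpha$, and let $b_n\rightharpoonup b$ be smooth drifts with $\norm{b_n}_{C^\alpha}\le K$. We run the construction for each $b_n$ with the same layers, starting at $J_n=\max\{n,J(b_n)\}$. The resulting objects carry a superscript $n$. We fix $k$ and consider $n\ge k$.

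\begin{lemma}\label{lem:cauchy}
The maps $\Theta_k^n$, for all $n$ and all outcomes in $\Omega_k^n$, lie in a deterministic compact subset of $C^1(Q_k,V_k)$. Moreover, as $n,n'\to\infty$,
\[
1_{\Omega_k^n\cap\Omega_k^{n'}}\,\sup_{Q_k}\big(\norm{\Theta^n_k-\Theta_k^{n'}}+\norm{\cR_k^n-\cR_k^{n'}}\big)\to0\qquad\text{in probability.}
\]
\end{lemma}

\begin{proof}
Let $\varpi_j$ be the modulus of continuity of $DF^n_j$. By \eqref{eq:resolvent}, $\varpi_j(t)\le C\varpi_{j+1}(2t)$. Hence (C) gives
\[
\varpi_k(t)\le C^jr_j^{-\lambda}\omega_j(2^jt)\qquad\text{for }k\le j\le J_n .
\]
As $t\to0$ the right-hand side tends to $C^jr_j^{3-\lambda}$, which is arbitrarily small for large $j$. For the finitely many $n$ with $J_n<j$, the map $DF_k^n$ has a deterministic Lipschitz constant. So the derivatives are equicontinuous. They are bounded by (A), and the Arzelà--Ascoli theorem gives the first claim.

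For the second claim we compare potentials. Let $\tilde U_0,\tilde U_1$ satisfy (A) at level $i+1$. Then so does $\tilde U_t=(1-t)\tilde U_0+t\tilde U_1$, and this suffices to define $U_t$ and $\Phi_t$ by \eqref{eq:defU}. The cancellation that we used to compute $\nabla U$ also gives $\partial_tU_t=(\tilde U_1-\tilde U_0)\circ\Phi_t$. Writing $\osc=\sup-\inf$, we conclude that
\[
\osc_{Q_i}(U_1-U_0)\le\osc_{Q_{i+1}}(\tilde U_1-\tilde U_0).
\]
We iterate this and use (D). On $\Omega_k^n\cap\Omega_k^{n'}$, for $k\le i\le j\le\min\{n,n'\}$,
\[
\osc_{Q_i}(U_i^n-U_i^{n'})\le\osc_{Q_j}(U_j^{0,n}-U_j^{0,n'})+4r_j^\mu .
\]
For fixed $j$, the first term on the right tends to zero in probability by Lemma \ref{lem:frozen}. Since $\mu>0$ and $j$ is arbitrary, the left-hand side tends to zero in probability on $\Omega_k^n\cap\Omega_k^{n'}$.

The second derivatives are bounded by (A), and $Q_i$ is a finite-dimensional ball. Hence $F_i^n-F_i^{n'}\to0$ uniformly on $Q_i$, in the same sense, for each $i\ge k$. By the contraction property this also holds for $\Phi_i^n-\Phi_i^{n'}$. Finally, \eqref{eq:bilip} gives $\cR_k^n=f_j+\Phi^n_{j-1}\circ\dots\circ\Phi^n_k+O(r_j^H)$ for $k<j\le n$. The claim follows.
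\end{proof}

\begin{lemma}\label{lem:limit}
There is a random finite set $\cS(b)$ of odd cardinality, which does not depend on the sequence $(b_n)$, such that $\Sol(b_n)\to\cS(b)$ and $\#\Sol(b_n)\to\#\cS(b)$ in probability.
\end{lemma}

\begin{proof}
Let $\eta>0$. By \eqref{eq:good} we can choose $k$ such that $\Omega_k^n$ and $\{\sup_j\norm{Z_{\le j}}\le r_k^{-1}\}$ both have probability at least $1-\eta$, for all $n\ge k$. The Gaussian vector $Z_{\le k}$ has a bounded density on $V_k$. It is independent of $\Omega_k^n$ and $\Theta^n_k$. By Lemmas \ref{lem:cauchy} and \ref{lem:sard}, there are $\delta\in(0,1)$ and events $\Xi_n$ with $P(\Xi_n)\ge1-3\eta$ on which the hypotheses of Lemma \ref{lem:reduction} hold, and on which:
\begin{enumerate}
\item[(a)] $Z_{\le k}$ is a regular value of $\Theta_k^n$, and distinct solutions of the reduced equation are at least $\delta$ apart;
\item[(b)] if $w\in\frac12Q_k$ and $t=\norm{\Theta_k^n(w)-Z_{\le k}}\le\delta$, then there is a solution within distance $t/\delta$ of $w$.
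\end{enumerate}
On $\Xi_n$ the map $\Theta_k^n-Z_{\le k}$ differs from the identity by $O(r_k^{-1})$, while $Q_k$ has radius $r_k^{-3}$. So all its zeros lie in $\frac12Q_k$ and its Brouwer degree is one. By (a), the number of zeros is finite and odd. By Lemma \ref{lem:reduction} and \eqref{eq:bilip}, $\Sol(b_n)$ has the same cardinality and is $\delta/2$-separated.

Suppose that $\Xi_n\cap\Xi_{n'}$ occurs and that $t=\sup\norm{\Theta_k^n-\Theta_k^{n'}}<\delta^2/2$. By (b), every solution of either reduced equation is within $t/\delta<\delta/2$ of a solution of the other. Together with (a), this gives
\[
\#\Sol(b_n)=\#\Sol(b_{n'}),\qquad d_{\mathcal H}(\Sol(b_n),\Sol(b_{n'}))\le2t/\delta+\sup\norm{\cR_k^n-\cR_k^{n'}} .
\]
Since $\eta$ is arbitrary, Lemma \ref{lem:cauchy} shows that the sets and their cardinalities are Cauchy in probability. Call the limits $\cS(b)$ and $\mathfrak n$. Then $\mathfrak n$ is finite and odd.

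A Hausdorff limit of sets with $\mathfrak n$ points has at most $\mathfrak n$ points. Conversely, a set at distance less than $\delta/4$ from a $\delta/2$-separated set has at least as many points as that set. Thus $\#\cS(b)=\mathfrak n$ almost surely. Interlacing two approximating sequences shows that the limit does not depend on the sequence.
\end{proof}

It remains to identify the limit when $b$ is a function.

\begin{lemma}\label{lem:identify}
Let $b\in C^\alpha$ be a bounded Borel function, and let $b_n$ be its mollifications with a smooth, compactly supported probability density. Suppose that almost surely, for every $K'>0$,
\begin{equation}\label{eq:L1}
\sup\big\{\norm{(b_n-b)(Z+v)}_{L^1}\ \big|\ \norm v_{C^1(\T)}\le K'\big\}\to0 .
\end{equation}
Then $\cS(b)=\Sol(b)$ almost surely.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\Sol(b_n)\to\cS(b)$ almost surely. Every $u$ in $\Sol(b)$ or in $\Sol(b_n)$ satisfies $\norm{u-Z}_{C^1}\le K'$, with $K'$ depending only on $\norm b$.

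Let $u\in\cS(b)$, and choose $u_n\in\Sol(b_n)$ with $u_n\to u$. Since $G$ is compact from $L^\infty$ to $C^1$, we also have $\norm{u-Z}_{C^1}\le K'$. For fixed $l$, $b_l(u_n)\to b_l(u)$ uniformly. With \eqref{eq:L1} this gives $b_n(u_n)\to b(u)$ in $L^1$. Hence $u\in\Sol(b)$.

For the converse, take the events $\Xi_n$ of the previous proof, with $k$ so large that $2\norm b\le r_k^{-1}$. With probability at least $1-3\eta$, infinitely many of them occur. Every $u\in\Sol(b)$ solves
\[
u=Z+G(b_n(u)+e_n),\qquad e_n=(b-b_n)(u).
\]
Here $\norm{e_n}\le2\norm b$, and $\norm{e_n}_{L^1}\to0$ by \eqref{eq:L1}. We apply Lemma \ref{lem:reduction} i), letting first $n$ and then $i$ tend to infinity. With (b) and \eqref{eq:bilip}, it shows that the distance from $u$ to $\Sol(b_n)$ tends to zero along those $n$ for which $\Xi_n$ occurs. So $u\in\cS(b)$. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

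\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:limit} defines $\cS(b)$ as a limit of measurable functions of $Z$ and gives i). For bounded continuous $b$ the mollifications converge locally uniformly. So \eqref{eq:L1} holds, and ii) follows from Lemma \ref{lem:identify}.

For iii), let $\tilde b_n=\sum_{N\le N_n}b_n^{(N)}$. By Lemma \ref{lem:limit} we can choose $N_n\ge n$ such that, with probability at least $1-1/n$, the sets $\Sol(\tilde b_n)$ and $\cS(b_n)$ have equal cardinality and distance at most $1/n$. The drifts $\tilde b_n$ are smooth and $\tilde b_n\rightharpoonup b$. A second application of Lemma \ref{lem:limit} gives iii).
\end{proof}

\section{The exponent $-1/H$ is optimal}\label{sec:opt}

The counterexample uses the classical fact that a rapidly oscillating potential lowers the energy at second order. We place the oscillations far from the range of $Z$, where they create a deep well. The argument is deterministic.

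\begin{proof}[Proof of Theorem \ref{thm:opt}]
Choose $H'<H$ and $\beta$ with $1/H'<\beta<-\alpha$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and equal to $1$ on $[1,\infty)$. Set
\[
B_N(t)=N^{\beta-1}\chi(t-\log N)\sin(Nt),\qquad b_N=B_N' .
\]
The functions $\sin(Nt)$ and $\cos(Nt)$ have $C^\alpha$ norm $O(N^\alpha)$, and multiplication by a smooth function with bounded derivatives is bounded on $C^\alpha$. Hence $\norm{b_N}_{C^\alpha}\lesssim N^{\beta+\alpha}\to0$. Also $Z\in\Sol(b_N)$ as soon as $\log N>\norm Z$.

Since $B_N$ is bounded and smooth, the functional
\[
\mathcal J(v)=\int_{\T}\Big(\tfrac12v^2+\tfrac12|\nabla v|^2-B_N(Z+v)\Big)
\]
has a minimizer $v_N\in H^1(\T)$, and $u_N=Z+v_N$ belongs to $\Sol(b_N)$. If $\min\mathcal J<0$, then $u_N$ must exceed $\log N$ somewhere. So it suffices to show that $\min\mathcal J<0$ for large $N$.

Let $h=N^{-1/H'}$, so that $Nh\to0$. For large $N$ we have $N|Z(x)-Z(y)|\le1$ whenever $|x-y|\le h$. Let $\varphi_h$ be a standard non-negative mollifier supported in the ball of radius $h$. For $\vartheta\in[0,2\pi]$ define
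\[
\tau_\vartheta=2\log N+\vartheta/N,\qquad S_\vartheta=N(Z+\tau_\vartheta),\qquad\psi_\vartheta=\varphi_h*\cos S_\vartheta,\qquad v_\vartheta=\tau_\vartheta+h\psi_\vartheta .
\]
Then $\norm{v_\vartheta}\lesssim\log N$ and $\norm{\nabla v_\vartheta}\lesssim1$. For large $N$ the cutoff equals $1$ on the range of $Z+v_\vartheta$. By Taylor's formula,
\[
N^{1-\beta}B_N(Z+v_\vartheta)=\sin(S_\vartheta+Nh\psi_\vartheta)\ge\sin S_\vartheta+Nh\,\psi_\vartheta\cos S_\vartheta-\tfrac12(Nh)^2 .
\]
We average over $\vartheta$. The first term disappears. The average of $\psi_\vartheta\cos S_\vartheta$ at a point $x$ is
\[
\frac12\int\varphi_h(x-y)\cos\big(N(Z(x)-Z(y))\big)\,dy\ge\frac14 .
\]
Hence $\min\mathcal J\le C(\log N)^2-\frac15N^{\beta-1/H'}$ for large $N$, and this tends to $-\infty$.
\end{proof}

\section{Equations driven by white noise}\label{sec:WN}

Let $\xi$ be white noise and $d\in\{2,3\}$. The field $Z=G\xi$ satisfies $E\scalar{Z,\psi}^2=\scalar{\psi,G^2\psi}$. So it is $H$-non-degenerate with $H=2-d/2$, and it is almost surely Hölder continuous of every order below $H$. This gives $\alpha_*=0$ for $d=2$. For $d=3$, both terms in \eqref{eq:alphastar} equal $-2$. It remains to treat discontinuous drifts.

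\begin{proof}[Proof of Theorem \ref{thm:WN}]
Let $d=3$ and $H=\frac12$. We verify \eqref{eq:L1} for a fixed integer $K'$. For $\norm v_{C^1}\le K'$, let $\pi_v$ be the image of Lebesgue measure under $Z+v$. Its Fourier transform is $\hat\pi_v(\tau)=\int e^{i\tau(Z+v)}$.

Fix $v$ and $N\le|\tau|\le2N$. We condition on $f$ and on all layers except $Z_{j(N)}$, and apply Lemma \ref{lem:onefreq} with $\psi=1$ and $t=N^{12/5+\kappa}$. This gives
\[
P\big(|\hat\pi_v(\tau)|>CN^{-3/5+7\kappa}\big)\le C\exp(-N^{24/5+2\kappa}).
\]
A ball of $C^1(\mathbb T^3)$ has a $\delta$-net in the supremum norm with at most $\exp(C\delta^{-3})$ elements \cite{KT}. We take $\delta=N^{-8/5}$, together with a net of mesh $1/N$ for $\tau$. Passing to the nets changes $\hat\pi_v(\tau)$ by $O(N^{-3/5}+(\norm Z+K')/N)$. By a union bound and the Borel--Cantelli lemma, almost surely
\[
\sup_v\sup_\tau\,(1+|\tau|)^{3/5-7\kappa}|\hat\pi_v(\tau)|<\infty .
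\]
Our choice of $\kappa$ gives $\frac35-7\kappa>\frac12$. By Plancherel's theorem, the measures $\pi_v$ have densities that are bounded in $L^2(\R)$ uniformly in $v$. They are supported in a common compact interval. Since $b_n\to b$ in $L^2_{\mathrm{loc}}$, the Cauchy--Schwarz inequality gives \eqref{eq:L1}. Lemma \ref{lem:identify} finishes the proof.
\end{proof}

\appendix
\section*{Appendix}

\section{Wavelet bases}\label{app:wavelets}

We use the following result of Daubechies \cite{Daub}, see also \cite{Meyer}. For every $q\in\mathbb N$ there is a compactly supported $\phi\in C^q(\R^d)$ with integral one and these properties:
\begin{itemize}
\item its integer translates are orthonormal and sum to one;
\item $\phi(\cdot/2)$ is a finite linear combination of these translates;
\item $\sum_{x\in\mathbb Z^d}\scalar{p,\phi(\cdot-x)}\phi(\cdot-x)=p$ for every polynomial $p$ of degree less than $q$.
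\end{itemize}
The function $\phi_{k,x}$ is the periodization of $\phi((\cdot-x)/r_k)$. Recall that $q>m+2$ and $m>d+2$.

\begin{lemma}\label{lem:wavelet}
The bounds \eqref{eq:green} hold. Moreover, for smooth $\psi$,
\[
\sum_kr_k^{2H}\sum_{x\in\Lambda_k}\scalar{\psi,\phi_{k,x}}^2\lesssim\scalar{\psi,G^{H+d/2}\psi}.
\]
\end{lemma}

\begin{proof}
We regard functions on $\T$ as periodic functions on $\R^d$. An operator with kernel $A(x,y)$ on $\R^d$ satisfies $\wnorm A_k\le\sup_x\int|A(x,y)|(1+|x-y|/r)^m\,dy$. This gives $\wnorm{P_k}_k\lesssim1$, and $\wnorm{e^{t\Delta}}_k\lesssim1$ for $t\le r^2$.

Let $t\ge r^2$. The projection $P_k$ is local and reproduces polynomials of degree less than $q$. By Taylor's formula, the kernel of $(1-P_k)e^{t\Delta}$ is bounded by $C(r/\sqrt t)^qt^{-d/2}e^{-c|x-y|^2/t}$. The same bound holds for its transpose $e^{t\Delta}(1-P_k)$. Both operators therefore have weighted norm $O((r/\sqrt t)^{q-m})$. Now $G=\int_0^\infty e^{-t}e^{t\Delta}dt$ and $G-P_kGP_k=(1-P_k)G+P_kG(1-P_k)$. Hence
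\[
\wnorm{G-P_kGP_k}_k\lesssim r^2+\int_{r^2}^\infty(r/\sqrt t)^{q-m}dt\lesssim r^2 .
\]

For the last claim we use $|\hat\phi(\tau)|\lesssim(1+|\tau|)^{-q}$. Parseval's identity on $\Lambda_k$ and the Cauchy--Schwarz inequality give
\[
\sum_x\scalar{\psi,\phi_{k,x}}^2\lesssim r_k^d\sum_{n\in\mathbb Z^d}|\hat\psi(n)|^2(1+r_k|n|)^{-q}.
\]
Since $q>2H+d$, we have $\sum_kr_k^{2H+d}(1+r_k|n|)^{-q}\lesssim(1+|n|)^{-2H-d}$, and the claim follows.
\end{proof}

\section{A Hoeffding-type inequality}

The following inequality takes the place of the martingale inequality used in \cite{Le,Kern}.

\begin{lemma}\label{lem:hoeffding}
Let $Y_1,\dots,Y_n$ be real random variables with $|Y_i|\le a$. Suppose that they can be divided into $l$ classes, each consisting of independent variables. Then for $t>0$,
\[
P\Big(\Big|\sum_i(Y_i-EY_i)\Big|>t\,l\,a\sqrt n\Big)\le2l\,e^{-t^2/2}.
\]
\end{lemma}

\begin{proof}
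By Hoeffding's inequality \cite{Hoeff}, the centered sum over one class exceeds $ta\sqrt n$ in absolute value with probability at most $2e^{-t^2/2}$. Take a union bound over the classes.
\end{proof}

\section{A uniform version of Sard's theorem}

\begin{lemma}\label{lem:sard}
Let $Q$ be a closed ball around $0$ in a finite-dimensional normed space $V$. Let $\mathcal C\subset C^1(Q,V)$ be compact, and let $Y$ be a random vector in $V$ that has a density. For every $\eta>0$ there is $\delta\in(0,1)$ such that, for each $\Theta\in\mathcal C$, the following holds with probability at least $1-\eta$:
\begin{enumerate}
\item[\upshape(a)] $Y$ is a regular value of $\Theta$, and distinct points of $\Theta^{-1}(Y)$ are at least $\delta$ apart;
\item[\upshape(b)] every $w\in\frac12Q$ with $\norm{\Theta(w)-Y}\le\delta$ is within $\delta^{-1}\norm{\Theta(w)-Y}$ of $\Theta^{-1}(Y)$.
\end{enumerate}
\end{lemma}

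\begin{proof}
Sard's theorem holds for $C^1$ maps between spaces of equal dimension. So for fixed $\Theta$, the random variable
\[
\mathfrak m(\Theta)=\min_{w\in Q}\big(\norm{\Theta(w)-Y}+|\det D\Theta(w)|\big)
\]
is almost surely positive. It is continuous in $\Theta\in\mathcal C$, uniformly in $Y$. By compactness there is $\delta_1>0$ such that $P(\mathfrak m(\Theta)\ge2\delta_1)\ge1-\eta$ for all $\Theta\in\mathcal C$.

On this event, $\norm{\Theta(w)-Y}\le\delta_1$ implies $\norm{D\Theta(w)^{-1}}\le C_1$, where $C_1$ depends only on $\mathcal C$ and $\delta_1$. By equicontinuity there is $\varrho>0$, less than half the radius of $Q$, such that $\norm{D\Theta(w)-D\Theta(w')}\le(2C_1)^{-1}$ whenever $\norm{w-w'}\le\varrho$. For $w$ as above, the map
\[
w'\mapsto w'-D\Theta(w)^{-1}(\Theta(w')-Y)
\]
is therefore $\frac12$-Lipschitz on $\{w'\in Q\mid\norm{w'-w}\le\varrho\}$. Its fixed points are the solutions in this set. So there is at most one of them, which gives (a) for $\delta\le\varrho$. If $w\in\frac12Q$ and $t:=2C_1\norm{\Theta(w)-Y}\le\varrho$, the map sends the closed ball of radius $t$ around $w$ into itself. This gives (b) for small $\delta$.
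\end{proof}

\end{document}
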